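\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb, enumerate}

\newcommand\br{\mathbb{R}}
\newcommand\bc{\mathbb{C}}
\newcommand\ve{\varepsilon}
\newcommand\la{\lambda}
\newcommand\ri{\mathrm{i}}
\newcommand\id{\mathrm{id}}
\newcommand\Ric{\operatorname{Ric}}\newcommand\scal{\operatorname{scal}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\End{\operatorname{End}}
\newcommand\Span{\operatorname{Span}}
\newcommand\cH{\mathcal{H}}
\newcommand\cV{\mathcal{V}}
\newcommand\<{\langle}
\renewcommand\>{\rangle}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Ball-homogeneous manifolds which are not locally homogeneous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
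A Riemannian manifold is ball-homogeneous if the volume of a small geodesic ball depends only on its radius. We show that a ball-homogeneous manifold need not be locally homogeneous, even up to a conformal change of the metric. This settles a problem going back to Kowalski and Vanhecke. Closed counterexamples exist in every dimension $n \ge 10$. Moreover, for every $k$ there is a closed counterexample whose curvature tensor and its first $k$ covariant derivatives are, at every point, those of a fixed homogeneous space.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

In this paper we ask whether a Riemannian manifold must be locally homogeneous if its points cannot be told apart by their curvature or by the volumes of the geodesic balls around them.

Let $M_0$ be a Riemannian homogeneous space, let $o \in M_0$ and let $k \ge 0$. We say that a Riemannian manifold $M^n$ is \emph{modelled on $M_0$ to order $k$}, if every $P \in M^n$ admits a linear isometry $T_PM^n \to T_oM_0$ which carries $R, \nabla R, \dots, \nabla^k R$ to the corresponding tensors of $M_0$. Such a manifold is curvature homogeneous, and it has the same Weyl tensor as $M_0$ in the sense of \cite{Nik}. For most symmetric models the latter condition alone is decisive. By Nikolayevsky's Weyl-Schouten Theorem \cite{Nik}, if $M_0$ is symmetric, has dimension $n>5$ and has no de Rham factors of constant curvature, then a manifold having the same Weyl tensor as $M_0$ is locally conformally equivalent to it. This fails for general homogeneous models, and one would like to know what further information forces homogeneity. The classical candidate is the volume of geodesic balls \cite{GV}.

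\begin{definition*}[\cite{KV}]
A Riemannian manifold is called \emph{ball-homogeneous}, if the volume of every sufficiently small geodesic ball depends only on its radius, and not on its centre.
\end{definition*}

Equivalently, in the analytic case, infinitely many scalar curvature invariants are constant, namely the Taylor coefficients of the volume. Locally homogeneous spaces, harmonic spaces and D'Atri spaces are all ball-homogeneous. The notion was introduced by Kowalski and Vanhecke in 1982, and the main problem about it has been the following (see \cite{KV,CTV,CV1,CV2}):
\begin{quote}
\emph{is every ball-homogeneous Riemannian manifold locally homogeneous?}
\end{quote}
The answer is yes for surfaces, and it is known to be yes under various additional assumptions on the curvature \cite{CTV,CV1}, for instance for semi-symmetric spaces \cite{CV2}. By \cite{PTV}, local homogeneity does follow if \emph{all} the scalar curvature invariants are constant. To our knowledge, the general problem has remained open in every dimension $n \ge 3$.

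We show that the answer is no, and that it remains no for manifolds modelled on a homogeneous space to any prescribed order.

\begin{theorem*}
There exist closed real-analytic ball-homogeneous Riemannian manifolds in which no nonempty open subset is conformally equivalent to a locally homogeneous manifold. Such metrics exist, arbitrarily $C^\infty$-close to the standard product metric, on each of the following manifolds and with the following additional properties.
\begin{enumerate}[\rm 1.]
\item \label{it:1}
On $S^7 \times T^d$ for every $d \ge 3$, and on $S^7 \times S^3 \times S^3 \times S^3$. For \emph{every} $r>0$, all the balls of radius $r$ have the same volume as the balls of radius $r$ in a fixed compact homogeneous space.
\item \label{it:2}
On $S^{N-1} \times T^{8q}$, where $N=16^q$, for every $q \ge 1$. For every $r>0$, all the balls of radius $r$ have the same volume, and the only local Killing vector fields are the translations of the torus.
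\item \label{it:3}
On $S^7 \times T^{14k+64}$ for every $k \ge 0$. The metric is modelled on a homogeneous space to order $k$.
\end{enumerate}
In all three cases, all the local heat invariants are constant.
\end{theorem*}

Thus there are counterexamples in every dimension $n \ge 10$, and there are simply connected ones of positive Ricci curvature. By assertion~\ref{it:2}, the algebra of local Killing fields of a ball-homogeneous $n$-manifold can have dimension less than $2\log_2 n$. By assertion~\ref{it:3}, the Weyl-Schouten Theorem of \cite{Nik} does not extend to general homogeneous models even if one also assumes compactness, agreement with the model to order $k$, and the constancy of all the volume and heat invariants. Here the dimension has to grow with $k$, by Singer's theorem \cite{Sin}. The dimensions $3 \le n \le 9$ remain open, and we make no claim about D'Atri spaces.

The construction builds on earlier work. Metrics of our type on the product of a sphere and a torus come from the theory of isospectral manifolds \cite{GGSWW,Sza}. In particular, Szab\'o \cite{Sza} used two inequivalent Clifford systems to obtain an isospectral pair in which one metric is homogeneous and the other is not. Our metrics on $S^7 \times T^3$ are, up to the choice of constants, of his type. The idea of replacing a quaternionic structure by a general Clifford system is familiar from \cite{FKM}. The main new point is that the \emph{distance function} from a point does not detect the Clifford system, and that this stays true when the torus is replaced by an arbitrary principal torus bundle. For assertion~\ref{it:3} we couple the octonionic frame on $S^7$ to a homogeneous torus bundle whose jet of finite order has symmetries which the bundle itself lacks. Homogeneous spaces with such hidden symmetries are known from \cite{Meu}, and our device of matching the Gram matrices of jets recalls the moduli of minimal immersions of spheres \cite{DW}.

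\smallskip

In Section~\ref{s:thm} we define the metrics and deduce the Theorem from three propositions. Proposition~\ref{p:dist}, on the distance function and the heat kernel, is proved in Section~\ref{s:dist}. Proposition~\ref{p:kill}, on the Killing fields, is proved in Section~\ref{s:kill}. In Section~\ref{s:model} we prove Proposition~\ref{p:model}, which supplies the curvature homogeneous examples.

\section{Proof of the Theorem}
\label{s:thm}

A \emph{Clifford system} on $\br^N$ is a collection $J=(J_1, \dots, J_m)$ of skew-symmetric operators such that
\begin{equation}\label{eq:cliff}
J_iJ_j+J_jJ_i=-2\delta_{ij}\,\id .
\end{equation}
Let $S \subset \br^N$ be the unit sphere, with the round metric $g_S$. For every $x \in S$, the vectors $x, J_1x, \dots, J_mx$ are orthonormal. Fix positive numbers $\ve_1, \dots, \ve_m$ and define the operators $L_i$ and the one-forms $\eta_i$ on $S$ by
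\[
L_i=\ve_iJ_i, \qquad \eta_i=\<L_ix,dx\>.
\]

Let $T^m=\br^m/2\pi\mathbb{Z}^m$ and let $Z \to B$ be a principal $T^m$-bundle over a complete connected Riemannian manifold $(B,g_B)$. Let $V_1, \dots, V_m$ be its fundamental vector fields and let $\theta_1, \dots, \theta_m$ be the components of a connection form. Put $g_Z=g_B+\sum_i \theta_i^2$. We call $Z$ \emph{homogeneous}, if the bundle automorphisms which preserve $g_B$ and every $\theta_i$ act transitively on $Z$. On $M=S \times Z$ consider the metric
\begin{equation}\label{eq:g}
g^J=g_S+g_B+\sum\nolimits_{i=1}^m \omega_i^2, \qquad \omega_i=\theta_i+\eta_i .
\end{equation}
The projection $M \to S \times B$ is a Riemannian submersion whose fibres are flat totally geodesic tori. The metric $g^J$ is complete, and its Riemannian measure is the product of those of $g_S$ and $g_Z$. We denote by $d^J$ its distance function and by $k^J_t$ its heat kernel.

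\begin{proposition}\label{p:dist}
Let $J$ and $J'$ be two Clifford systems of $m$ operators on $\br^N$, and let $x,x' \in S$. Let $O$ be an orthogonal transformation of $\br^N$ such that $Ox=x'$ and $OJ_ix=J'_ix'$ for all $i$. Then for all $y \in S$, all $z,w \in Z$ and all $t>0$,
\begin{align}
d^{J}\big((x,z),(y,w)\big)&=d^{J'}\big((x',z),(Oy,w)\big), \label{eq:d}\\
k^{J}_t\big((x,z),(y,w)\big)&=k^{J'}_t\big((x',z),(Oy,w)\big). \label{eq:k}
\end{align}
\end{proposition}

Such a transformation $O$ always exists, as it only has to carry one orthonormal system to another. It need not intertwine $J$ and $J'$, so in general $O \times \id$ is not an isometry.

\begin{lemma}\label{l:ball}
Suppose that $Z$ is homogeneous.
\begin{enumerate}[\rm 1.]
\item For all $r,t>0$, the volume of the ball of radius $r$ about $P$ in $(M,g^J)$ and the number $k^J_t(P,P)$ depend neither on $P \in M$, nor on $J$.
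\item The norm of the Weyl tensor $W$ of $g^J$ is constant. If it is nonzero, then every locally homogeneous metric conformal to $g^J$ on a connected open set is a constant multiple of $g^J$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Given $(x,z), (x',z') \in M$ and two Clifford systems $J,J'$, choose $O$ as in Proposition~\ref{p:dist}. Choose a bundle automorphism $\phi$ of $Z$ which preserves $g_B$ and every $\theta_i$ and maps $z$ to $z'$. Then $\id \times \phi$ is an isometry of $g^{J'}$. By \eqref{eq:d}, the diffeomorphism $O \times \phi$ maps the $g^J$-ball of radius $r$ about $(x,z)$ onto the $g^{J'}$-ball of radius $r$ about $(x',z')$. It preserves the product measure, so the two balls have equal volumes. The claim about the heat kernel follows in the same way from \eqref{eq:k}.

2. Up to nonzero factors, the first two nontrivial coefficients in the expansion of the volume of a small ball are $\scal$ and
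\[
-3\|R\|^2+8\|\Ric\|^2+5\scal^2-18\Delta \scal
\]
(see \cite{GV}; our Laplacian is $\Delta=\operatorname{div}\operatorname{grad}$). The second local heat invariant is a nonzero multiple of
\[
2\|R\|^2-2\|\Ric\|^2+5\scal^2+12\Delta \scal
\]
(see \cite{Gil}). All three functions are constant by assertion~1. Hence $\scal$, $\|\Ric\|$ and $\|R\|$ are constant, and so is $\|W\|$. The norm of the Weyl tensor of $\varphi^2 g^J$ equals $\varphi^{-2}\|W\|$. If that metric is locally homogeneous and $W \ne 0$, then $\varphi$ must be constant.
\end{proof}

It remains to choose $Z$ and $J$ so that $g^J$ is not locally homogeneous. For $m \ge 3$, the operator $J_1J_2J_3$ is a symmetric involution, and we define a function on $M$ by
\begin{equation}\label{eq:f}
f(x,z)=\<J_1J_2J_3x,x\>.
\end{equation}
Unless $J_1J_2J_3=\pm\id$, this function is not constant on any nonempty open set. By a \emph{local Killing field} we mean a Killing vector field on a connected open set. On a locally homogeneous manifold, the local Killing fields span every tangent space. So it is enough to show that they all annihilate $f$.

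\begin{proposition}\label{p:kill}
Let $m \ge 3$ and $N \ge 8$. Let $a_1, \dots, a_m$ be distinct positive numbers and let $\ve_i=\ve a_i$. Suppose that one of the following holds:
\begin{enumerate}[\rm (a)]
\item $Z=T^d$, $d \ge m$, is the standard flat torus and $\theta_i=dz_i$ for $i \le m$;
\item $m=3$, $N=8$ and $Z=S^3 \times S^3 \times S^3$ is the product of three unit spheres, with their Hopf fibrations and Hopf forms $\theta_i$.
\end{enumerate}
Then for all sufficiently small $\ve>0$, every local Killing field of $g^J$ annihilates $f$. If moreover $Z=T^m$ and the operators $J_i$ generate the algebra $\End(\br^N)$, then every local Killing field is a linear combination of $V_1, \dots, V_m$ with constant coefficients.
\end{proposition}

\begin{proposition}\label{p:model}
Let $m=7$, $N=8$, $\ve_1=\dots=\ve_7=\ve$, and let $J_i$ be the left multiplications by the standard imaginary octonions. For every $k \ge 0$ and all sufficiently small $\ve>0$, there is a homogeneous bundle $Z$ over the Euclidean space $B=\br^{14k+57}$ such that:
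\begin{enumerate}[\rm 1.]
\item $g^J$ descends to an analytic metric on $S^7 \times T^{14k+64}$, which tends to the standard product metric as $\ve \to 0$;
\item $g^J$ is modelled on a homogeneous space to order $k$;
\item every local Killing field of $g^J$ annihilates $f$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of the Theorem assuming Propositions~\ref{p:dist}, \ref{p:kill} and \ref{p:model}]
In Propositions~\ref{p:kill} and \ref{p:model} the bundle $Z$ is homogeneous and the metric $g^J$ is analytic. By Lemma~\ref{l:ball}, $g^J$ is ball-homogeneous and its local heat invariants are constant. Both properties are local, so they pass to the closed quotient in Proposition~\ref{p:model}.

As $\ve \to 0$, the metrics converge smoothly to standard products. None of these products is conformally flat, so $W \ne 0$ for small $\ve$. By Lemma~\ref{l:ball} and the remarks after \eqref{eq:f}, no nonempty open set is conformally equivalent to a locally homogeneous manifold, provided that $J_1J_2J_3 \ne \pm\id$.

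For assertion~\ref{it:1}, identify $\br^8$ with $\mathbb{H}^2$ and put
\[
J_1(x_1,x_2)=(\mathbf{i}x_1,\mathbf{i}x_2), \quad J_2(x_1,x_2)=(\mathbf{j}x_1,\mathbf{j}x_2), \quad J_3(x_1,x_2)=(\mathbf{k}x_1,-\mathbf{k}x_2).
\]
Then $J_1J_2J_3(x_1,x_2)=(-x_1,x_2)$, and we apply Proposition~\ref{p:kill}. Let $J'$ be the Clifford system of the left multiplications by $\mathbf{i},\mathbf{j},\mathbf{k}$ on $\mathbb{H}^2$. Its centraliser $Sp(2)$ is transitive on $S^7$, so $g^{J'}$ is homogeneous. By Lemma~\ref{l:ball}, balls of equal radii in $g^J$ and in $g^{J'}$ have equal volumes.

If $m \ge 4$, then $J_1J_2J_3$ anticommutes with $J_4$, so it is traceless and differs from $\pm\id$. For $m=8q$, the Clifford algebra defined by \eqref{eq:cliff} is isomorphic to $\End(\br^N)$ with $N=16^q$. Hence assertion~\ref{it:2} follows from Proposition~\ref{p:kill} and Lemma~\ref{l:ball}. Assertion~\ref{it:3} follows from Proposition~\ref{p:model}.
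\end{proof}

\section{Proof of Proposition~\ref{p:dist}: the distance and the heat kernel}
\label{s:dist}

For $\la \in \br^m$ denote $L_\la=\sum_i \la_iL_i$ and $|\la|_\ve^2=\sum_i \ve_i^2\la_i^2$. By \eqref{eq:cliff} we have $L_\la^2=-|\la|_\ve^2\,\id$. Therefore
\begin{equation}\label{eq:xi}
\xi(\la):=e^{-L_\la}x=\cos|\la|_\ve\; x-\frac{\sin|\la|_\ve}{|\la|_\ve}\,L_\la x .
\end{equation}
The map $\xi$ extends to an entire map $\bc^m \to \bc^N$. Define $\xi'$ in the same way from $J'$ and $x'$. The right-hand side of \eqref{eq:xi} is a linear combination of $x, J_1x, \dots, J_mx$ whose coefficients depend only on $\la$, so
\begin{equation}\label{eq:Oxi}
O\xi(\la)=\xi'(\la), \quad \text{for all } \la \in \bc^m .
\end{equation}
We will show that the distance and the heat kernel from $(x,z)$ depend on $J$ and $x$ only through the map $\xi$.

\begin{proof}[Proof of \eqref{eq:d}]
Write a covector at $(x,z)$ as $(p,\zeta)$, where $p \in x^\perp \subset \br^N$ and $\zeta \in T^*_zZ$, and put $\la_i=\zeta(V_i)$. Then $\zeta=\zeta_B+\sum_i\la_i\theta_i$, with $\zeta_B$ pulled back from $B$, and
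\[
p+\zeta=\Big(p-\sum\nolimits_i\la_i\eta_i\Big)+\zeta_B+\sum\nolimits_i\la_i\omega_i .
\]
So the squared norm of the covector is $\|p-L_\la x\|^2+\|\zeta\|_{g_Z}^2$. The Hamiltonian of the geodesic flow on $T^*S \times T^*Z$ is therefore $H=H_1+H_2+H_3$, where
\[
H_1=-\<p,L_\la x\>, \qquad H_2=\tfrac12\|p\|^2, \qquad H_3=\tfrac12\|\zeta\|_{g_Z}^2+\tfrac12|\la|_\ve^2 .
\]
The functions $\<p,L_ix\>$ are the momenta of Killing fields of $S$, so they Poisson commute with $H_2$. The functions $\la_i$ generate the action of $T^m$ on $T^*Z$, so they Poisson commute with each other and with $H_3$. It follows that $H_1,H_2,H_3$ pairwise commute. Their flows are complete, and the geodesic flow is the composition of the three.

The flow of $H_1$ preserves $\la$ and sends $(x,p)$ to $(e^{-tL_\la}x,e^{-tL_\la}p)$. Put
\[
q=e^{-L_\la}p .
\]
At time one, this flow has moved $(x,p)$ to $(\xi(\la),q)$. It has translated $\zeta$ by the element of $T^m$ with the components
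\[
\tau_i=-\int_0^1\<e^{-tL_\la}p,L_ie^{-tL_\la}x\>\,dt
=-\Big\<q,\int_0^1e^{-(1-t)L_\la}L_ie^{-tL_\la}x\,dt\Big\>.
\]
By the formula for the derivative of the matrix exponential,
\begin{equation}\label{eq:tau}
\tau_i=\Big\<q,\frac{\partial\xi}{\partial\la_i}(\la)\Big\>.
\end{equation}
The flow of $H_2$ is the geodesic flow of $S$. The flow of $H_3$ commutes with $T^m$ and does not involve $J$; let $E(\zeta) \in Z$ be the foot point of the image of $\zeta$ at time one. Then the geodesic with the initial covector $(p,\zeta)$ arrives at time one at the point
\begin{equation}\label{eq:exp}
\Big(\cos\|q\|\;\xi(\la)+\frac{\sin\|q\|}{\|q\|}\,q,\ \ \tau\cdot E(\zeta)\Big).
\end{equation}
Its length is $\sqrt{2H}$. As $\sum_i\la_i\,\partial\xi/\partial\la_i=-L_\la\xi$, we have
\begin{equation}\label{eq:H}
H=\sum\nolimits_i\la_i\tau_i+\tfrac12\|q\|^2+H_3(\zeta).
\end{equation}

Thus the geodesics $[0,1] \to (M,g^J)$ starting at $(x,z)$ are parametrised by the pairs $(q,\zeta)$ with $\zeta \in T_z^*Z$ and $q \perp \xi(\la)$. By \eqref{eq:Oxi}, the map $(q,\zeta) \mapsto (Oq,\zeta)$ is a bijection onto the set of pairs which parametrise the geodesics of $g^{J'}$ starting at $(x',z)$. By \eqref{eq:tau} it preserves $\tau$, so by \eqref{eq:H} it preserves the length. By \eqref{eq:exp} it sends a geodesic ending at $(y,w)$ to a geodesic ending at $(Oy,w)$. Both metrics are complete, so taking the minimum of the lengths gives \eqref{eq:d}.
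\end{proof}

\begin{proof}[Proof of \eqref{eq:k}]
Let $Y_i$ be the Killing field $x \mapsto L_ix$ on $S$, and put $Y_\la=\sum_i\la_iY_i$. The fields $Y_i$ and $V_i$ preserve the Riemannian measure of $M$. So the formula for $H$ shows that the Laplacian of $g^J$ is
\[
\Delta=\Delta_S-2\sum\nolimits_iY_iV_i+\Delta_Z+\sum\nolimits_i\ve_i^2V_i^2 .
\]
For $\la \in \mathbb{Z}^m$, let $L^2_\la(Z)$ be the subspace of $L^2(Z)$ on which every $V_i$ acts as the multiplication by $\ri\la_i$. Then $L^2(M)=\bigoplus_\la L^2(S) \otimes L_\la^2(Z)$, and on the summand labelled by $\la$,
\[
e^{t\Delta}=e^{t(\Delta_S-2\ri Y_\la)} \otimes e^{t(\Delta_Z-|\la|_\ve^2)} .
\]
The second factor does not involve $J$.

The orthogonal projection onto the spherical harmonics of degree $l$ has the kernel $C_l(\<x,y\>)$, where $C_l$ is a polynomial. The field $Y_\la$ preserves this finite-dimensional space, and the restriction of $e^{\sigma Y_\la}$ to it has the kernel $C_l(\<e^{\sigma L_\la}x,y\>)$. This is clear for real $\sigma$, and follows for complex $\sigma$ by analyticity. So the kernel of the first factor is
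\[
\sum\nolimits_{l \ge 0}e^{-tl(l+N-2)}\,C_l\big(\<\xi(2\ri t\la),y\>\big).
\]
By \eqref{eq:Oxi}, it does not change when $(J,x,y)$ is replaced by $(J',x',Oy)$. Hence the two sides of \eqref{eq:k} have the same Fourier coefficients with respect to the action of $T^m$ on $w$, and so they are equal.
\end{proof}

\section{Proof of Proposition~\ref{p:kill}: Killing fields}
\label{s:kill}

We first compute the Ricci tensor of \eqref{eq:g}. Let $\Omega_i=d\omega_i=d\theta_i+d\eta_i$, viewed as two-forms on the Riemannian product $S \times B$, and identify tangent vectors of $S \times B$ with their horizontal lifts. O'Neill's formulas for a submersion with totally geodesic fibres \cite[Chapter~9]{Bes} give, for a horizontal vector $X$,
\begin{equation}\label{eq:ric}
\begin{gathered}
\Ric(X,X)=\Ric_{S\times B}(X,X)-\tfrac12\sum\nolimits_i\|\Omega_i(X,\cdot)\|^2,\\
\Ric(X,V_i)=\tfrac12(\delta\Omega_i)(X), \qquad
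\Ric(V_i,V_j)=\tfrac14\<\Omega_i,\Omega_j\>.
\end{gathered}
\end{equation}
Here $\delta$ is the codifferential and $\<\Omega_i,\Omega_j\>=\sum_{\alpha,\beta}\Omega_i(e_\alpha,e_\beta)\Omega_j(e_\alpha,e_\beta)$ for an orthonormal basis $e_\alpha$.

Let $c=N-2$ be the Einstein constant of $S$. For $X,X' \in T_xS$ we have $d\eta_i(X,X')=2\ve_i\<J_iX,X'\>$. From \eqref{eq:cliff} and the fact that $\eta_i$ is dual to a Killing field we obtain
\begin{equation}\label{eq:eta}
\begin{gathered}
\|d\eta_i(X,\cdot)\|^2=4\ve_i^2\big(\|X\|^2-\<J_ix,X\>^2\big),\\
\delta d\eta_i=2c\,\eta_i, \qquad \<d\eta_i,d\eta_j\>=4c\,\ve_i^2\delta_{ij}.
\end{gathered}
\end{equation}
Denote by $\cH$ the horizontal lift of $TS$, and by $X_i \in \cH$ the horizontal lift of the unit vector field $J_ix$.

We will use the following elementary fact. If a symmetric tensor invariant under a Killing field $K$ has a simple eigenvalue, then $K$ commutes with the corresponding unit eigenvector field.

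\begin{proof}[Proof of Proposition~\ref{p:kill}]
The metric $g_Z$ is Einstein, with the Einstein constant $b=0$ in case (a) and $b=2$ in case (b). Put $\rho=c-2\sum_j\ve_j^2$. By \eqref{eq:ric} and \eqref{eq:eta}, every plane $\Span(X_i,V_i)$ is invariant under the Ricci operator, which acts on it by the constant matrix
\begin{equation}\label{eq:block}
\begin{pmatrix}\rho+2\ve_i^2 & c\ve_i\\ c\ve_i & b+c\ve_i^2\end{pmatrix}.
\end{equation}
On the orthogonal complement of these planes, the only possible eigenvalues are $\rho$ and $b$.

The larger eigenvalue of \eqref{eq:block} is
\[
\rho+\Big(2+\frac{c^2}{c-b}\Big)a_i^2\ve^2+O(\ve^4).
\]
In case (b), where $c=6$, the smaller one is $2-3a_i^2\ve^2+O(\ve^4)$. In case (a), the determinant of \eqref{eq:block} is $-2c\,\ve_i^2\sum_{j\ne i}\ve_j^2$, so the smaller eigenvalue is
\[
-2a_i^2(\|a\|^2-a_i^2)\,\ve^4+O(\ve^6).
\]
The numbers $a_i^2(\|a\|^2-a_i^2)$ are nonzero. They are pairwise distinct, because the difference of two of them is $(a_i^2-a_j^2)(\|a\|^2-a_i^2-a_j^2)$ and $m \ge 3$. So in both cases, for small $\ve>0$, the $2m$ eigenvalues of the matrices \eqref{eq:block} are simple eigenvalues of the Ricci operator.

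Let $K$ be a local Killing field. It commutes with the corresponding $2m$ unit eigenvector fields. The fields $X_i$ and $V_i$ are linear combinations of these with constant coefficients, so $K$ commutes with all $X_i$ and $V_i$. Therefore $K$ annihilates the function
\[
g^J([X_1,X_2],X_3)=\<(J_2J_1-J_1J_2)x,J_3x\>=2f .
\]

Now let $Z=T^m$ and suppose that the $J_i$ generate $\End(\br^N)$. As $K$ commutes with the $V_i$, it locally projects to a Killing field $x \mapsto Ax$ of $S$, where $A$ is skew-symmetric. As $K$ commutes with the $X_i$, the operator $A$ commutes with the $J_i$. So $A$ is scalar, and hence $A=0$. Thus $K=\sum_i\kappa_iV_i$, where the $\kappa_i$ are locally functions on $S$. Then $0=\mathcal{L}_Kg^J=2\sum_id\kappa_i\,\omega_i$, which shows that the $\kappa_i$ are constant.
\end{proof}

\section{Proof of Proposition~\ref{p:model}: curvature homogeneous examples}
\label{s:model}

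For the octonionic Clifford system, the group $\mathrm{Spin}(7) \subset SO(8)$ is transitive on $S^7$, and for every $U \in \mathrm{Spin}(7)$ there exists $A \in SO(7)$ such that
\begin{equation}\label{eq:spin}
U^{-1}J_iU=\sum\nolimits_jA_{ij}J_j, \quad \text{and hence} \quad U^*\eta_i=\sum\nolimits_jA_{ij}\eta_j .
\end{equation}
We construct a homogeneous bundle $Z$ on which the rotations $\theta_i \mapsto \sum_jA_{ij}\theta_j$ can be realised to a high order, but not exactly.

Put $r=k+4$. By the Vandermonde determinant, there exists $\nu \in \br^r$ such that
\begin{equation}\label{eq:nu}
\sum\nolimits_{l=1}^r\nu_l\,l^{2\alpha}=0 \quad \text{for } 0 \le \alpha \le k+2, \qquad
\sum\nolimits_{l=1}^r\nu_l\,l^{2(k+3)} \ne 0 .
\end{equation}
Choose distinct real numbers $t_1, \dots, t_7$ so small that all $1+t_i\nu_l$ are positive. Let $F=(\bc^r)^7$, viewed as a real Euclidean space, and let $\gamma_i$ be the curve in the $i$-th summand of $F$ given by
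\[
\gamma_i(s)=\big(\sqrt{1+t_i\nu_l}\;e^{\ri ls}\big)_{l=1}^r .
\]
The inner products of the derivatives of these curves do not depend on $s$:
\begin{equation}\label{eq:gram}
\<\gamma_i^{(\alpha)},\gamma_j^{(\beta)}\>=\delta_{ij}\operatorname{Re}(\ri^{\alpha-\beta})\sum\nolimits_{l=1}^r(1+t_i\nu_l)\,l^{\alpha+\beta}.
\end{equation}
Let $\bar\gamma_i$ be the curves obtained by replacing every $t_i$ by zero. We need three facts.

\smallskip
\emph{Fact 1.} For $0 \le \alpha,\beta \le k+2$ we have
$\<\gamma_i^{(\alpha)},\gamma_j^{(\beta)}\>=\<\bar\gamma_i^{(\alpha)},\bar\gamma_j^{(\beta)}\>=\delta_{ij}G_{\alpha\beta}$, where $G_{\alpha\beta}$ does not depend on $i$ and $j$.

\smallskip
\emph{Fact 2.} The seven numbers $\|\gamma_i^{(k+3)}\|^2$ are distinct.

\smallskip
\emph{Fact 3.} For every $s$, the vectors $\gamma_i^{(\alpha)}(s)$, $1 \le i \le 7$, $\alpha \ge 1$, span $F$.

\smallskip
The first two follow from \eqref{eq:nu} and \eqref{eq:gram}. The third holds because the frequencies $1, \dots, r$ are distinct and positive and all the amplitudes are nonzero.

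Take $B=\br \times F$, with the coordinates $(s,u)$ and the Euclidean metric, so that $\dim B=14k+57$. Take $Z=B \times T^7$ and
\[
\theta_i=dz_i+\ve\<\gamma_i(s),du\>.
\]
The metric \eqref{eq:g} becomes
\begin{equation}\label{eq:gk}
g=g_S+ds^2+\|du\|^2+\sum\nolimits_{i=1}^7\big(dz_i+\ve\<\gamma_i(s),du\>+\ve\<J_ix,dx\>\big)^2 .
\end{equation}
Let $D$ be the skew-symmetric operator on $F$ which multiplies the $l$-th coordinate of every summand by $\ri l$. Then $\gamma_i(s+s_0)=e^{s_0D}\gamma_i(s)$, so the maps
\begin{equation}\label{eq:trans}
(s,u,z) \mapsto (s+s_0,\ e^{s_0D}u+u_0,\ z+z_0)
\end{equation}
preserve $g_B$ and every $\theta_i$. Hence $Z$ is homogeneous.

\begin{proof}[Proof of Proposition~\ref{p:model}]
1. The coefficients of \eqref{eq:gk} are analytic, $2\pi$-periodic in $s$ and independent of $u$ and $z$. So $g$ descends to $S^7 \times T^{14k+64}$. For $\ve=0$ it is the product metric.

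\smallskip

2. We work on the universal cover $S^7 \times \br \times F \times \br^7$. Let $\bar g$ and $\bar\omega_i$ be defined in the same way as $g$ and $\omega_i$, with $\bar\gamma_i$ in place of $\gamma_i$.

Fix $x_0 \in S^7$. Given $x_1 \in S^7$, choose $U \in \mathrm{Spin}(7)$ with $Ux_0=x_1$, and let $A$ be as in \eqref{eq:spin}. By Fact~1, the two families of vectors
\[
\gamma_i^{(\alpha)}(0) \qquad \text{and} \qquad \sum\nolimits_jA_{ij}\bar\gamma_j^{(\alpha)}(0), \qquad 1 \le i \le 7, \quad 0 \le \alpha \le k+2,
\]
have the same Gram matrix. So there exists an orthogonal transformation $Q$ of $F$ such that
\begin{equation}\label{eq:Q}
Q^{-1}\gamma_i(s)=\sum\nolimits_jA_{ij}\bar\gamma_j(s)+O(s^{k+3}).
\end{equation}
Define $\Phi(x,s,u,z)=(Ux,s,Qu,Az)$. By \eqref{eq:spin} and \eqref{eq:Q}, we have $\Phi^*\omega_i=\sum_jA_{ij}\bar\omega_j+O(s^{k+3})$, and so
\[
\Phi^*g=\bar g+O(s^{k+3}).
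\]
The tensors $R, \nabla R, \dots, \nabla^kR$ at a point depend only on the $(k+2)$-jet of the metric. Hence $d\Phi$ is a linear isometry which carries these tensors of $\bar g$ at $(x_0,0,0,0)$ to those of $g$ at $(x_1,0,0,0)$. Every point is mapped to a point of the latter form by one of the isometries \eqref{eq:trans} of $g$.

It remains to see that $\bar g$ is homogeneous. If $\gamma_i$ is replaced by $\bar\gamma_i$, then \eqref{eq:Q} holds with no error term for $Q=A \otimes \id$ on $F=\br^7 \otimes \bc^r$. The corresponding maps $\Phi$ are isometries of $\bar g$. Together with the maps \eqref{eq:trans}, they generate a transitive group.

\smallskip

3. Let $K$ be a local Killing field of $g$.

\smallskip
\emph{Step 1. For small $\ve>0$, the field $K$ commutes with $\partial_s$.}

By Fact~1, the positive numbers $v_1=\|\gamma_i'\|$ and $v_2=\|\gamma_i''\|$ do not depend on $i$. By \eqref{eq:gram}, the fourteen vectors $\gamma_i',\gamma_i''$ are mutually orthogonal. We have $d\theta_i=\ve\,ds \wedge \<\gamma_i',du\>$ and $\delta d\theta_i=-\ve\<\gamma_i'',du\>$. By \eqref{eq:ric} and \eqref{eq:eta}, the Ricci operator acts as follows:
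\begin{itemize}
\item $\partial_s$ is an eigenvector, with the eigenvalue $-\frac72v_1^2\ve^2$;
\item the horizontal lift of each $\gamma_i'$ is an eigenvector, with the eigenvalue $-\frac12v_1^2\ve^2$;
\item the span of $X_i$, $V_i$ and the horizontal lift of $\gamma_i''/v_2$ is invariant, with the matrix
\[
\begin{pmatrix}
6-12\ve^2 & 6\ve & 0\\
6\ve & (6+\frac12v_1^2)\ve^2 & -\frac12v_2\ve\\
0 & -\frac12v_2\ve & 0
\end{pmatrix},
\]
whose eigenvalues are $6+O(\ve^2)$ and $\pm\frac12v_2\ve+O(\ve^2)$;
\item the Ricci operator vanishes on the orthogonal complement of all these vectors.
\end{itemize}
So for small $\ve>0$, the eigenvalue of the unit field $\partial_s$ is simple, and $[K,\partial_s]=0$.

\smallskip
\emph{Step 2. The field $K$ preserves the distributions $\cH$ and $\cV=\Span(V_1, \dots, V_7)$.}

By Step~1, $K$ preserves the tensors $h_\alpha=(\mathcal{L}_{\partial_s})^\alpha g$, $\alpha \ge 1$. From \eqref{eq:gk},
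\begin{equation}\label{eq:h}
h_\alpha=2\ve\sum\nolimits_i\<\gamma_i^{(\alpha)},du\>\,\omega_i+(\text{a quadratic form in } du).
\end{equation}
Suppose that a vector $X$ lies in the kernel of every $h_\alpha$. Then $0=h_\alpha(X,V_i)=\ve\<\gamma_i^{(\alpha)},du(X)\>$, so $du(X)=0$ by Fact~3. It follows that $0=h_1(X,\cdot)=\ve\sum_i\omega_i(X)\<\gamma_i',du\>$, so $\omega_i(X)=0$ for all $i$. Conversely, a vector annihilated by $du$ and by all $\omega_i$ lies in the kernel of every $h_\alpha$.

Thus the common kernel of the tensors $h_\alpha$ is the orthogonal sum $\br\partial_s \oplus \cH$, and so $K$ preserves $\cH$. By \eqref{eq:eta}, the forms $d\eta_i$ are linearly independent at every point, so $\cH+[\cH,\cH]$ is the orthogonal sum $\cH \oplus \cV$. Therefore $K$ preserves $\cV$.

\smallskip
\emph{Step 3. The field $K$ annihilates $f$.}

By Step~2, $K$ preserves the quadratic form $V \mapsto \|h_{k+3}(V,\cdot)\|^2$ on $\cV$. By \eqref{eq:h} and \eqref{eq:gram}, this form is diagonal in the orthonormal basis $V_i$, with the eigenvalues $\ve^2\|\gamma_i^{(k+3)}\|^2$. These are distinct by Fact~2, so $K$ commutes with every $V_i$.

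Hence $K$ preserves the forms $\omega_i=g(V_i,\cdot)$, and so it preserves the restrictions of $d\omega_i$ to $\cH$. Identify $\cH$ with $x^\perp$ and let $\Pi$ be the orthogonal projection of $\br^8$ onto $x^\perp$. These restrictions correspond to the operators $2\ve\,\Pi J_i\Pi$. Therefore $K$ annihilates the function $\Tr(\Pi J_1\Pi J_2\Pi J_3)$.

Expand this trace using $\Pi=\id-xx^t$. A term with at least two factors $xx^t$ contains a factor $\<J_ix,x\>=0$. The product $J_1J_2J_3$ is traceless and is unchanged by cyclic permutations of its factors. So
\[
\Tr(\Pi J_1\Pi J_2\Pi J_3)=\Tr(J_1J_2J_3)-3\<J_1J_2J_3x,x\>=-3f,
\]
and $Kf=0$, as required.
\end{proof}

\begin{remark}
The two kinds of homogeneity in assertion~\ref{it:3} of the Theorem have different sources. Curvature homogeneity comes from $\mathrm{Spin}(7)$, which acts only on a jet of finite order. Ball-homogeneity comes from the transformations $O$ of Proposition~\ref{p:dist}, and holds to all orders. We do not claim that the balls of $g$ have the same volumes as those of the model $\bar g$.
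\end{remark}

\end{document}
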